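\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bg}{\mathbf g}
\newcommand{\bw}{\mathbf w}
\newcommand{\bT}{\mathbf T}
\newcommand{\TT}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Square function on M\'etivier groups]{Stein's square function on M\'etivier groups beyond the Stein--Tomas range}
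\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a M\'etivier group with layers of dimensions $d_1,d_2$, and let $d=d_1+d_2$. We prove that Stein's square function $\fS^\alpha(\cL)$ of the sub-Laplacian is bounded on $L^p(G)$ for all $\alpha>d(\frac12-\frac1p)$ when $p\ge 2+\frac{8}{3(d_1-1)}$, and when $p\geq4$ on the first Heisenberg group. This enlarges the known range on every M\'etivier group. It gives sharp theorems for spectral multipliers and maximal Bochner--Riesz means in the same range.

We also prove a new necessary condition, which shows that the order $d(\frac12-\frac1p)$ is too small when $p<\frac{2d_1}{d_1-1}$. Hence the range $p\ge4$ on the first Heisenberg group is optimal, and the Bochner--Riesz conjecture with the topological dimension is false on every M\'etivier group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main results}

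\subsection{Stein's square function}
The square function of the Bochner--Riesz means on $\R^n$ goes back to Stein \cite{St}. Its $L^p$ bounds control radial multipliers and their maximal operators \cite{CGT,Ca85}. For $p>2$, the natural condition on its order is $\alpha>\max\{n(\frac12-\frac1p),\frac12\}$. Carbery \cite{Ca83} proved that this suffices in the plane. Christ \cite{Ch} and Seeger \cite{Se86} proved it in the Stein--Tomas range $p\ge\frac{2(n+1)}{n-1}$; see \cite{GOW} for later progress. The full range follows from the local smoothing theorem recently announced in \cite{OAI}, which we do not use.

We study the same question for sub-Laplacians, with the topological dimension in place of $n$. It turns out that the Euclidean condition remains correct well beyond the Stein--Tomas range, but not for all $p$.

\subsection{Stein's square function on M\'etivier groups}
Let $G=\R^{d_1}\times\R^{d_2}$ be a two-step stratified group, with product
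\[
(x,u)(x',u')=(x+x',u+u'+\tfrac12[x,x']).
\]
For $\mu\in\R^{d_2}$ define the skew-symmetric matrix $J_\mu$ by $\langle J_\mu x,x'\rangle=\mu\cdot[x,x']$. We assume that $G$ is a \emph{M\'etivier group}, that is, $J_\mu$ is invertible for $\mu\ne0$. Then $d_1$ is even and $d_2<d_1$. The Heisenberg groups $\mathbb H^n$ are examples, and $d_1=2$ only for $\mathbb H^1$. Put $d=d_1+d_2$ and $Q=d_1+2d_2$.

The sub-Laplacian is $\cL=-\sum_jX_j^2$, where $X_j=\partial_{x_j}+\frac12[x,e_j]\cdot\nabla_u$. We write
\[
S_R^\alpha(\cL)=\Big(1-\frac{\cL}{R^2}\Big)_+^\alpha,\qquad
\fS^\alpha(\cL)f=\Big(\int_0^\infty|\partial_tS_t^\alpha(\cL)f|^2\,t\,dt\Big)^{1/2},
\]
and $S_*^\alpha(\cL)f=\sup_{R>0}|S_R^\alpha(\cL)f|$. Throughout, $\sigma=\frac12-\frac1p$.

The following result of Singh extends a multiplier theorem of Niedorf \cite{Ni}.

\begin{theorem}[{\cite[Theorem 1.2]{Si}}]\label{thm:old}
Let $d_2\ge2$ and $\mathfrak p_G\le p<\infty$. Then $\fS^\alpha(\cL)$ is bounded on $L^p(G)$ for $\alpha>d\sigma$. Here $\mathfrak p_G=2+\frac4{d_2-1}$, except that $\mathfrak p_G$ is larger if $(d_1,d_2)\in\{(4,3),(8,6),(8,7)\}$ and $G$ is not of Heisenberg type.
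\end{theorem}

Its proof rests on restriction estimates, which fail when $d_2=1$ \cite{Mu}. On the Heisenberg groups, M\"uller, Niedorf, Seeger and Stovall \cite{MNSS} recently obtained the multiplier theorem of order $d\sigma$ for
\[
p\ge\frac{2(d+1)}{d-2}=2+\frac6{d_1-1},
\]
by means of a square function estimate for the wave equation. They ask for larger ranges and for extensions to M\'etivier groups.

Define
\[
p_*=4\quad\text{if }d_1=2,\qquad p_*=2+\frac8{3(d_1-1)}\quad\text{if }d_1\ge4 .
\]
Our first main result is the following.

\begin{theorem}\label{thm:main}
Let $G$ be any M\'etivier group and let $p_*\le p<\infty$. If $\alpha>d(\frac12-\frac1p)$, then
\[
\|\fS^\alpha(\cL)f\|_{L^p(G)}\le C\|f\|_{L^p(G)}.
\]
\end{theorem}

The exponent $p_*$ is smaller than the Stein--Tomas exponent $2+\frac4{d_1-1}$ of the first layer. That exponent is in turn smaller than those of \cite{Si} and \cite{MNSS}. For example, the range of \cite{MNSS} is $p\ge8$ on $\mathbb H^1$ and $p\ge4$ on $\mathbb H^2$, whereas ours is $p\ge4$ and $p\ge26/9$.

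The order $d\sigma$ cannot be lowered; see \cite{MMN,MNSS}. Singh \cite[Conjecture 1.12]{Si} conjectured that $S_*^\alpha(\cL)$ is bounded on $L^p(G)$ for all $p\geq2$ and $\alpha>\max\{d\sigma-\frac12,0\}$. Our second main result gives a further obstruction. Put
\[
\alpha_G(p)=\max\Big\{d\sigma,\ \frac13+\frac{d_1+3d_2}3\,\sigma\Big\}.
\]

\begin{theorem}\label{thm:nec}
Let $G$ be any M\'etivier group and let $2\le p<\infty$.
\begin{enumerate}
\item If $\alpha>\frac12$ and $\fS^\alpha(\cL)$ is bounded on $L^p(G)$, then $\alpha\ge\alpha_G(p)$.
\item If $\alpha\ge0$ and $S_1^\alpha(\cL)$ is bounded on $L^p(G)$, then $\alpha\ge\alpha_G(p)-\frac12$.
\end{enumerate}
\end{theorem}

The number $\mathcal N=d_1+3d_2$ is the geodesic dimension of $G$ (see \cite{Ri}). The second term in $\alpha_G(p)$ exceeds $d\sigma$ exactly when $p<\frac{2d_1}{d_1-1}$. It exceeds $\frac12$ exactly when $p>\frac{2\mathcal N}{\mathcal N-1}$.

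\subsection{Spectral multipliers and maximal Bochner--Riesz means}
Fix a nonzero $\varphi\in C_c^\infty(0,\infty)$ and put $\|F\|_{L^2_{s,sloc}}=\sup_{t>0}\|\varphi F(t\cdot)\|_{L^2_s}$.

\begin{corollary}\label{cor:app}
Let $p_*\le p<\infty$.
\begin{enumerate}
\item If $s>d\sigma$ and $\|F\|_{L^2_{s,sloc}}<\infty$, then $F(\cL)$ is bounded on $L^p(G)$ and on $L^{p'}(G)$.
\item If $\alpha>d\sigma-\frac12$, then $S_*^\alpha(\cL)$ is bounded on $L^p(G)$, and $S_R^\alpha(\cL)f\to f$ almost everywhere as $R\to\infty$ for every $f\in L^p(G)$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:conj}
If $\frac{2\mathcal N}{\mathcal N-1}<p<\frac{2d_1}{d_1-1}$, there is $\alpha>\max\{d\sigma-\frac12,0\}$ for which none of the operators
\[
S_1^\alpha(\cL),\qquad S_*^\alpha(\cL),\qquad \fS^{\alpha+1/2}(\cL)
\]
is bounded on $L^p(G)$. Thus \cite[Conjecture 1.12]{Si} fails on every M\'etivier group. If $G=\mathbb H^1$ and $\frac52<p<\infty$, each of these operators is bounded for all $\alpha>\max\{3\sigma-\frac12,0\}$ if and only if $p\ge4$.
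\end{corollary}

\begin{remark}
\begin{enumerate}
\item Two questions remain open. For $d_1\ge4$, we do not know whether the order $d\sigma$ suffices for $\frac{2d_1}{d_1-1}\le p<p_*$. We also do not determine the optimal order for $2<p<\frac{2d_1}{d_1-1}$, even on $\mathbb H^1$.
\item Yang \cite{Ya} showed that the topological dimension fails, for $p$ near $1$ or $\infty$, on certain two-step groups which are not M\'etivier. Lee and Ryu \cite{LR} found a failure of the Euclidean Bochner--Riesz range for the Hermite operator.
\item For $d_1\ge4$ we combine decoupling \cite{BD} with a two-ends argument \cite{Wo}. This strategy is due to Wang and Wu \cite{WW}. Gan, He, Li and Wu \cite{GHLW} used it, with a density condition on wave packets, to reach $2+\frac8{3(n-1)}$ for local smoothing on $n$-manifolds; see also \cite{GHI}. Lemma \ref{lem:weighted} is a degenerate, variable coefficient version of the weighted form \cite{CIW} of refined decoupling \cite{GIOW}. For $d_1=2$ we use a broad--narrow iteration in the manner of \cite{BG}.
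\item Two additional difficulties occur on $G$. The central frequencies have no curvature, and a geodesic may wind arbitrarily often. We show that the resulting losses fit within the topological dimension. For the second difficulty we use exact evolution formulas and a volume estimate, so no long-time parametrix is needed.
\end{enumerate}
\end{remark}

\noindent\textbf{Notational conventions.}
We write $A\lesssim B$ for $A\le CB$, and $D=-i\nabla$. Implicit constants may depend on $G$, on fixed cutoffs and exponents, and on a small number $\eps>0$. Constants $C$ in exponents do not depend on $\eps$. The convolution kernel of an operator $T$ is $\cK_T$, and $\mathcal M$ is the Hardy--Littlewood maximal operator on $G$.

\medskip
\noindent\textbf{Structure of the article.}
Section \ref{sec:prelim} contains the propagation estimates and a short-time parametrix. In Section \ref{sec:square} we prove a local square function estimate and deduce Theorem \ref{thm:main}. Section \ref{sec:app} contains the proofs of Theorem \ref{thm:nec} and of the corollaries.

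\section{Preliminaries and useful estimates on M\'etivier groups}\label{sec:prelim}

\subsection{Preliminaries on M\'etivier groups}
We use three standard facts.
\begin{itemize}
\item If $F$ is a Schwartz function, then so is $\cK_{F(\cL)}$, and each seminorm of the kernel is controlled by finitely many seminorms of $F$ \cite{Hu}.
\item The operator $\cos(t\sqrt\cL)$ has unit propagation speed for the sub-Riemannian distance \cite{Me}.
\item On the joint spectrum of $\cL$ and $D_u$ we have $|D_u|\lesssim\cL$.
\end{itemize}

Let $\lambda\gtrsim1$ and $h=1/\lambda$. We write $\mu$ both for $hD_u$ and for its spectral variable, and put
\[
P=hD_x+\tfrac12J_\mu x,\qquad H=h^2\cL=|P|^2,\qquad U(s)=e^{-isH/h}.
\]
For fixed $\mu$ the Hamiltonian $H$ is quadratic, and $P_jP_k-P_kP_j=ih(J_\mu)_{jk}$. The Heisenberg equations for $A(s)=U(-s)AU(s)$ can therefore be solved exactly:
\begin{equation}\label{eq:heis}
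P(s)=e^{2sJ_\mu}P,\qquad x(s)=x+2\int_0^sP(s')\,ds',\qquad u(s)=u+\int_0^s[x(s'),P(s')]\,ds'.
\end{equation}
The bracket is that of $G$. These identities hold on functions which are Schwartz in $x$ and smooth with compact support in $\mu$.

With numbers in place of operators, \eqref{eq:heis} is the Hamilton flow on $T^*G$. A unit speed geodesic $c$ is given by its \emph{data} $(x_c(0),u_c(0),P_0,\mu)$, where $|P_0|=1$, through
\begin{equation}\label{eq:geod}
\dot x_c(\ell)=e^{\ell J_\mu}P_0,\qquad \dot u_c(\ell)=\tfrac12[x_c(\ell),\dot x_c(\ell)].
\end{equation}
A point $Z\in T^*G$ with $P\ne0$ determines the geodesic $c_Z$ with data $(x,u,P/|P|,\mu/|P|)$. At time $s$, the trajectory of $Z$ lies over $c_Z(2|P|s)$.

Fix real cutoffs $\chi\in C_c^\infty(0,\infty)$ and $\psi\in C_c^\infty(\R^{d_2})$, and let $N\geq1$. We work in one of two cases:
\[
\text{(I)}\ \ \supp\psi\subset\{\tfrac12\le|\mu|\le2\};\qquad\qquad
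\text{(II)}\ \ \supp\psi\subset\{|\mu|\le2\}\ \text{ and }N=1 .
\]
Put $R=N\lambda$ and
\[
W(t)=e^{-it\sqrt H/h}\chi(H)\psi(hD_u).
\]
In case (I), $2\int_0^se^{2s'J_\mu}ds'=J_\mu^{-1}(e^{2sJ_\mu}-I)$, and $e^{2sJ_\mu}$ is orthogonal. Hence, in both cases, the following holds for $|s|\lesssim N$ and $\mu$ near $\supp\psi$:
\begin{equation}\label{eq:coeff}
\begin{gathered}
x(s)\text{ and }N^{-1}(u(s)-u)\text{ are polynomials in }x,P\\
\text{whose coefficients have $j$-th derivatives }O(N^j)\text{ in }\mu.
\end{gathered}
\end{equation}
To pass from $U$ to $W$ we use Fourier inversion. For $m\in C_c^\infty(0,\infty)$,
\begin{equation}\label{eq:sub}
e^{-it\sqrt H/h}m(H)=\int\rho(s)U(s)\,ds,\qquad
\rho(s)=\frac1{2\pi h}\int e^{i(sE-t\sqrt E)/h}m(E)\,dE .
\end{equation}
For fixed $m$ we have $|\rho|\lesssim h^{-1}$, and $|\rho(s)|\lesssim_kh^{-1}(1+|s|/h)^{-k}$ when $|s|\ge C|t|$.

\subsection{Kernel and wave packet estimates}
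Let $\mathcal B=\{(x,u):|x|\le R^\eps,\ |u|\le R^{2\eps}N\}$.

\begin{lemma}\label{lem:kernel}
For $|t|\lesssim N$ and every $k$,
\[
\|W(t)\|_{L^2\to L^\infty}\lesssim\lambda^{d/2},\qquad \int_{G\setminus\mathcal B}|\cK_{W(t)}|\lesssim_kR^{-k}.
\]
\end{lemma}

\begin{proof}
Since $\cK_{\chi(\cL)}$ is a Schwartz function, scaling gives
\[
\cK_{W(0)}(x,u)=h^{-d}\int e^{i\mu\cdot u/h}b(x/h,\mu)\,d\mu ,
\]
where $b$ is bounded in the Schwartz class and supported where $\mu\in\supp\psi$. Thus $\|\cK_{W(t)}\|_2\lesssim\lambda^{d/2}$, which is the first bound.

The operators $x,P,u$ act on $b(y,\mu)$ as $hy$, $D_y+\frac h2J_\mu y$ and $ih\partial_\mu$. Let $|s|\lesssim N$. By \eqref{eq:coeff}, $x(s)$ and $u(s)/N$ preserve the class of amplitudes whose $j$-th derivatives in $\mu$ have Schwartz seminorms $O(N^j)$ in $y$. Hence
\[
\|(1+|x|+|u|/N)^kU(s)\cK_{W(0)}\|_2\lesssim_k\lambda^{d/2}.
\]
For larger $|s|$ this holds with an additional power of $|s|$. Now apply \eqref{eq:sub} with $m=1$ on $\supp\chi$. We get
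\[
\|(1+|x|+|u|/N)^k\cK_{W(t)}\|_2\lesssim_kR\lambda^{d/2}.
\]
The Cauchy--Schwarz inequality gives the second bound.
\end{proof}

In the rest of this section $\lambda$ is large, $\lambda\ge R^\eps$, and $K\sim\lambda^\eps$ is a power of $2$. An error is \emph{negligible} if it is $O(h^k)$ for every $k$, relative to the size of the data, with rapid decay in unbounded parameters. Powers of $R$ do not affect this notion.

Take a Schwartz function $\varphi_0$ on $\R^d$ with $\|\varphi_0\|_2=1$ and compactly supported Fourier transform. For $Z=(z_0,\zeta_0)\in T^*G$ let
\[
\varphi_Z(z)=h^{-d/4}\varphi_0\big(h^{-1/2}(z-z_0)\big)e^{i\zeta_0\cdot(z-z_0)/h},\qquad dZ=(2\pi h)^{-d}dz_0\,d\zeta_0 .
\]
The map $f\mapsto\langle f,\varphi_Z\rangle$ is an isometry into $L^2(dZ)$.

\begin{lemma}\label{lem:packet}
Let $Z$ lie in a fixed compact set on which $|P|\sim1$. Let $|t|\lesssim N$ and $\theta=CKh^{1/2}$. Then $W(t)^*\varphi_Z$ is negligible in $L^2$ outside the set of $(x,u)$ such that
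\begin{equation}\label{eq:near}
|x-x_c(\ell)|\le\theta,\qquad|u-u_c(\ell)|\le N\theta
\end{equation}
for some $\ell$ with $|\ell+t|\le N\theta$ and some geodesic $c$ whose data are within $\theta$ of those of $c_Z$.
\end{lemma}

\begin{proof}
Put $E_0=|P(Z)|^2$. Since $\|(H-E_0)^k\varphi_Z\|_2\lesssim h^{k/2}$, we may insert a smooth cutoff to $|H-E_0|\le Kh^{1/2}$. Apply \eqref{eq:sub} with $-t$ in place of $t$ and with this cutoff included in $m$. Integration by parts shows that $\rho(s)$ is negligible unless
\[
|2\sqrt{E_0}\,s+t|\lesssim NKh^{1/2}.
\]
It remains to locate $U(s)\psi(hD_u)\varphi_Z$ for such $s$.

Write $Z=(x_0,u_0,\xi_0,\mu_0)$. Split $\psi(hD_u)\varphi_Z$ into $O(N^{d_2})$ pieces. Up to a normalizing factor, each piece has the form
\[
\int e^{i(\mu\cdot(u-u_0)+\xi_0\cdot(x-x_0))/h}\,
b\Big(\frac{x-x_0}{h^{1/2}},\frac{N(\mu-\mu_1)}{h^{1/2}}\Big)\,d\mu .
\]
Here $|\mu_1-\mu_0|\lesssim h^{1/2}$, and $b(y,y')$ is bounded in the Schwartz class and supported in $|y'|\le1$. The operators
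\[
x-x_0,\qquad hD_x-\xi_0,\qquad \mu-\mu_1,\qquad u-u_0
\]
act on $b$ as $h^{1/2}y$, $h^{1/2}D_y$, $h^{1/2}y'/N$ and $iNh^{1/2}\partial_{y'}$.

Let $(\bar x(s),\bar u(s))$ be the classical trajectory of $(x_0,u_0,\xi_0,\mu_1)$. By \eqref{eq:coeff},
\[
\frac{x(s)-\bar x(s)}{h^{1/2}}\qquad\text{and}\qquad\frac{u(s)-\bar u(s)}{Nh^{1/2}}
\]
act on $b$ as differential operators whose coefficients are polynomial in $y$ and uniformly smooth in $y'$. So the evolved piece has bounded moments of all orders in $(x-\bar x(s))/h^{1/2}$ and $(u-\bar u(s))/(Nh^{1/2})$. It is therefore negligible where either quantity exceeds $K$.
\end{proof}

\subsection{A volume estimate}
We consider only geodesics with bounded data, and with $|\mu|\gtrsim1$ in case (I). For a set $\fB$ of data, let $\Omega_{t,\theta}(\fB)$ be the set of $(x,u)$ satisfying \eqref{eq:near} for some $c\in\fB$ and some $\ell$ with $|\ell+t|\le1+N\theta$.

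In any space having $\mu$ among its coordinates, a \emph{$\theta$-section} is a union of balls of radius $\theta$ whose centres have $\theta$-separated $\mu$-coordinates. The $A\theta$-neighbourhood of a $\theta$-section is covered by $O(A^C)$ such sections.

\begin{lemma}\label{lem:volume}
Let $0<\theta\le1$ and $|t|\lesssim N$. If $\fB$ is a $\theta$-section, then
\[
|\Omega_{t,\theta}(\fB)|\lesssim N^{d_2+d_1/2-1}(1+N\theta)\,\theta^{d_1-1}.
\]
If $d_1=2$ and $\fb$ is one ball of radius $\theta$, then $|\Omega_{t,\theta}(\fb)|\lesssim N\theta^2$.
\end{lemma}

\begin{proof}
In case (II), each ball contributes the $O(\theta)$-neighbourhood of a curve of bounded length. There are $O(\theta^{-d_2})$ balls, so both claims follow.

In case (I), write $J_\mu=V_\mu\Lambda(b_\mu)V_\mu^{-1}$. Here $V_\mu$ is orthogonal, $b_\mu\in(0,\infty)^{d_1/2}$, and $\Lambda(b)$ has diagonal blocks $b_j\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. By semialgebraic choice, we can take $\mu\mapsto(V_\mu,b_\mu)$ semialgebraic. Its graph over $|\mu|\sim1$ is a bounded semialgebraic set of dimension $d_2$. Such a set is covered by $O(\theta^{-d_2})$ sets of diameter $\theta$ \cite[Chapter 5]{YC}.

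Hence $\fB$ splits into $O(\theta^{-d_2})$ classes on which the data, $V_\mu$ and $b_\mu$ vary by $O(\theta)$. Split each class into $O(N^{d_1/2-1})$ subclasses on which $b_\mu/|b_\mu|$ varies by $O(\theta/N)$.

Fix $c'$ in a subclass, with parameter $\mu'$. Let $c$ be another member, and put $\varrho=|b_\mu|/|b_{\mu'}|=1+O(\theta)$. For $|\ell|\lesssim N$,
\[
e^{\ell J_\mu}=e^{\varrho\ell J_{\mu'}}+O(\theta),\qquad J_\mu^{-1}=J_{\mu'}^{-1}+O(\theta).
\]
Since $x_c(\ell)=x_c(0)+J_\mu^{-1}(e^{\ell J_\mu}-I)P_0$, equation \eqref{eq:geod} gives
\[
x_c(\ell)=x_{c'}(\varrho\ell)+O(\theta),\qquad
\dot x_c(\ell)=\dot x_{c'}(\varrho\ell)+O(\theta),\qquad
u_c(\ell)=u_{c'}(\varrho\ell)+O(N\theta).
\]
The curve $c'$ has bounded Euclidean speed, and $\varrho\ell$ lies in an interval of length $O(1+N\theta)$. So the subclass contributes $O((1+N\theta)/\theta)$ boxes of volume $\theta^{d_1}(N\theta)^{d_2}$. Summing over the subclasses gives the first claim.

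If $d_1=2$, a ball consists of $O(1)$ subclasses. This proves the second claim when $N\theta\le1$. When $N\theta>1$, the variable $x$ lies within $O(\theta)$ of a circle and $u$ lies in an interval of length $O(N\theta)$. The claim follows again.
\end{proof}

\subsection{A short-time parametrix}\label{sub:param}
Write $z=(x_1,y)$ with $y=(x',u)\in\R^{d-1}$, and write $\omega=(\xi,\mu)\in\R^{d_1-1}\times\R^{d_2}$. Let $c_0$ be a small constant. For $|x|,|\xi|\le c_0$ and bounded $\mu$, let
\[
\phi(z,\omega)=u\cdot\mu+\phi_0(x,\omega)
\]
be the solution of
\[
|\nabla_x\phi_0+\tfrac12J_\mu x|=1,\qquad\phi_0(0,x',\omega)=x'\cdot\xi,\qquad\partial_{x_1}\phi_0>0 .
\]
Then $\phi_0=x_1\sqrt{1-|\xi|^2}+x'\cdot\xi+O(|x|^2)$. In particular,
\begin{equation}\label{eq:phase}
\partial_y\partial_\omega\phi=I+O(c_0),\qquad
\partial_{x_1}\partial_\xi^2\phi=-I+O(c_0),\qquad
\partial_y\partial_\omega^2\phi=O(c_0).
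\end{equation}
A \emph{ray} is a pair $\gamma=(\omega_\gamma,v_\gamma)\in\R^{d-1}\times\R^{d-1}$. By Hamilton--Jacobi theory, the curve $\partial_\omega\phi(z,\omega_\gamma)=v_\gamma$ is the geodesic through $(0,v_\gamma)$ with covector $\nabla\phi(\cdot,\omega_\gamma)$. Its data at $x_1=0$ depend smoothly on $\gamma$ and have the same $\mu$-coordinate.

For $E\sim1$ define
\[
T_Eg(z)=\lambda^{(d-1)/2}\int e^{i\lambda E\phi(z,\omega)}a(x,\omega,E)g(\omega)\,d\omega .
\]
The amplitude $a$ may depend on $h$. It is uniformly smooth and compactly supported in the domain of $\phi_0$. The Cauchy--Schwarz inequality and H\"ormander's $L^2$ theorem \cite{Ho} give
\begin{equation}\label{eq:trivial}
\|T_Eg\|_\infty\lesssim\lambda^{(d-1)/2}\|g\|_2,\qquad
\sup_{x_1}\|T_Eg(x_1,\cdot)\|_2\lesssim\|g\|_2 .
\end{equation}

Next we define wave packets at scale $r\in[h,1]$ around a point $z_B$. Put $\theta=(h/r)^{1/2}$, and let $\Theta$ be a smooth function supported in the unit ball with $\|\Theta\|_2=1$. Set $d\gamma=\lambda^{d-1}d\omega_\gamma\,dv_\gamma$ and
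\[
e_\gamma(\omega)=\Big(\frac E{2\pi\theta}\Big)^{\frac{d-1}2}\Theta\Big(\frac{\omega-\omega_\gamma}\theta\Big)
e^{-i\lambda E(\phi(z_B,\omega)+(v_\gamma-\partial_\omega\phi(z_B,\omega_\gamma))\cdot\omega)} .
\]
By Plancherel's theorem, $g\mapsto\langle g,e_\gamma\rangle$ is an isometry into $L^2(d\gamma)$. So $g=\int\langle g,e_\gamma\rangle e_\gamma\,d\gamma$, and the adjoint map is a contraction.

If $|x-x_B|\lesssim r$, the $\omega$-derivatives of order at least two of $\phi(z,\cdot)-\phi(z_B,\cdot)$ are $O(r)$. Since $\lambda r\theta^2=1$, integration by parts gives
\begin{equation}\label{eq:tube}
|T_Ee_\gamma(z)|\lesssim_k(r\theta)^{-\frac{d-1}2}\Big(1+\frac{|\partial_\omega\phi(z,\omega_\gamma)-v_\gamma|}{r\theta}\Big)^{-k}.
\end{equation}
The choice $r=1$, $z_B=0$ is called the \emph{top scale}.

\begin{lemma}\label{lem:param}
Let $c\ll c_0$ be a small constant and $B_0=\{|z|\le c\}$. There are finitely many choices of orthonormal coordinates in $\R^{d_1}$, each with an amplitude $a$ and an operator $\Gamma$, with the following properties.
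\begin{enumerate}
\item For $z\in B_0$ and any $t_0$, up to a negligible error,
\[
\int_0^c|W(t_0+t)f(z)|^2\,dt\lesssim\sum_\Gamma\int\big|T_E[(\Gamma W(t_0)f)(E,\cdot)](z)\big|^2dE .
\]
\item $\|\Gamma F\|_{L^2(dE\,d\omega)}\lesssim\|F\|_{L^2(CB_0)}$, and $\Gamma F$ is supported in a fixed compact set on which $E\sim1$ and $|\xi|\le c_0/2$.
\item At the top scale, $\langle(\Gamma\varphi_Z)(E,\cdot),e_\gamma\rangle$ is negligible unless $Z=(z,E'\nabla\phi(z,\omega))$ with $z\in CB_0$, $E'\sim1$, and
\[
|\gamma-\gamma(Z)|\le Kh^{1/2},\qquad\text{where }\gamma(Z)=(\omega,\partial_\omega\phi(z,\omega)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the local calculus of semiclassical Fourier integral operators \cite[Chapters 10--12]{Zw}. Put $F=W(t_0)f$, and take $\tilde\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $\supp\chi$.

For $|t|\le c$, write $e^{-it\sqrt H/h}\tilde\chi(H)$ as a superposition of the operators $\cos(s\sqrt\cL)$. The contribution of $|s|\ge2c$ is negligible. By finite propagation speed, we may therefore multiply $F$ by a cutoff supported in $CB_0$.

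The resulting function is microlocalized where $|P|\sim1$ and $|\mu|\le2$. A microlocal partition of unity writes it as a finite sum of terms $AF$, on each of which $P/|P|$ is very close to a fixed direction. We rotate this direction to $e_1$.

Solving the transport equations, which involve only $x$, gives an elliptic amplitude $a$ such that
\[
(H-E^2)(e^{i\lambda E\phi}a)=O(h^\infty)\qquad\text{for }|x|\le c_0/2 .
\]
The mixed Hessian of $E\phi$ in $z$ and $(E,\omega)$ is invertible. So
\[
\mathcal Fg=\lambda^{1/2}\int T_E[g(E,\cdot)]\,dE,
\]
cut off to $|z|\le c_0$, is a Fourier integral operator which is elliptic on the microsupport of $A$. Let $\Gamma$ be the composition of $A$ with a microlocal inverse of $\mathcal F$. This gives (2).

The operator $\Gamma$ quantizes the canonical transformation which takes $(z,E\nabla\phi(z,\omega))$ to the point over $(E,\omega)$ with covector $-\nabla_{E,\omega}(E\phi)$. Such an operator maps a coherent state to a function microlocalized within $O(K^{1/2}h^{1/2})$ of the image point. This gives (3).

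Multiplication by $e^{-isE^2/h}$ moves the microsupport by $O(|s|)$. Duhamel's formula therefore yields
\[
U(s)AF=\mathcal F(e^{-isE^2/h}\Gamma F)+O(h^\infty)\qquad\text{for }|s|\le Cc,
\]
together with all derivatives. By \eqref{eq:sub},
\[
e^{-it\sqrt H/h}\tilde\chi(H)AF=\mathcal F\big(e^{-itE/h}\tilde\chi(E^2)\Gamma F\big)+O(h^\infty)\qquad\text{for }|t|\le c .
\]
Plancherel's theorem in $t$ gives (1).
\end{proof}

\section{Square functions on M\'etivier groups}\label{sec:square}

\subsection{Local square function estimate on M\'etivier groups}
The main step towards Theorem \ref{thm:main} is the following.

\begin{proposition}\label{prop:local}
Let $p_*\le p<\infty$ and $\chi\in C_c^\infty(0,\infty)$. For $R\ge2$ and $\eps>0$,
\[
\Big\|\Big(\frac1R\int_{-R}^R|e^{-it\sqrt\cL}\chi(\cL)f|^2dt\Big)^{1/2}\Big\|_p\lesssim R^{d\sigma-\frac12+\eps}\|f\|_p .
\]
\end{proposition}

We derive it from a vector-valued estimate for the operators $T_E$. Let $\kappa$ range over a measure space, let $E_\kappa\sim1$, and let $\bg=(g_\kappa)$ be supported in the compact set of Lemma \ref{lem:param}(2). Put
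\[
\bT\bg=(T_{E_\kappa}g_\kappa)_\kappa,\qquad \|\bg\|^2=\int\|g_\kappa\|_2^2\,d\kappa ,
\]
and let $|\cdot|$ denote the norm of $L^2(d\kappa)$. Using top scale packets, with $E=E_\kappa$ in the $\kappa$-th component, define a measure on rays by
\[
d\nu(\gamma)=|\langle\bg,e_\gamma\rangle|^2\,d\gamma .
\]
Its total mass is $\|\bg\|^2$.

\begin{proposition}\label{prop:osc}
Let $M=\|\bg\|^2\le D$.
\begin{enumerate}
\item Suppose that $\nu(\fB)\le D\theta^{d_1-1}$ for all $\theta$-sections $\fB$ with $h^{1/2}\le\theta\le1$. Put $q=\frac{3d_1+1}4$. Then, for $X\subset B_0$,
\[
\int_X|\bT\bg|^2\lesssim\lambda^{\frac dq-1+C\eps}|X|^{\frac1q}M^{1-\frac1{2q}}D^{\frac1{2q}} .
\]
\item Let $d_1=2$. Suppose that $\nu(\fb)\le D\theta^2$ for all balls $\fb$ of radius $\theta\in[h^{1/2},1]$. Then
\[
\int_{B_0}|\bT\bg|^4\lesssim\lambda^{1+C\eps}MD .
\]
\end{enumerate}
\end{proposition}

We prove this in the next two subsections. First we show how it is used.

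\begin{proof}[Proof of Proposition \ref{prop:local}]
We may take $R$ dyadic and $\chi$ real. Decompose smoothly into the regions $|D_u|\lesssim1/R$ and $|D_u|\sim1/\lambda$, where $\lambda$ is dyadic and $1\lesssim\lambda<R$. There are $O(\log R)$ pieces. For the first one put $\lambda=R$. After dilation by $\lambda$, each piece becomes
\[
\cS f=\Big(\frac1N\int_{-N}^N|W(t)f|^2dt\Big)^{1/2},\qquad N=R/\lambda,
\]
in case (I) or (II).

Let $q=(p_*/2)'$. Thus $q=2$ if $d_1=2$, and $q=\frac{3d_1+1}4$ otherwise. We claim that, whenever $|f|\le\one_\Sigma$,
\begin{equation}\label{eq:claim}
\|\cS f\|_\infty^2\lesssim R^{d-1+C\eps},\qquad
\int_X(\cS f)^2\lesssim R^{\frac dq-1+C\eps}|X|^{\frac1q}|\Sigma|^{1-\frac1q}.
\end{equation}
The second inequality is a restricted weak type bound at $p_*$. Real interpolation then gives the proposition for $p>p_*$. For $p=p_*$, interpolate a slightly larger exponent with the trivial $L^2$ bound.

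\medskip\noindent\textbf{Localization.}
The set $\mathcal B$ is symmetric, and $|\mathcal B^k|\lesssim_k|\mathcal B|$. So $G$ is covered by left translates of $\mathcal B^2$ such that the corresponding translates of $\mathcal B^3$ have bounded overlap. By Lemma \ref{lem:kernel} and H\"older's inequality, it suffices to prove \eqref{eq:claim} for $X,\Sigma\subset\mathcal B^3$. In particular,
\begin{equation}\label{eq:mass}
\|f\|_2^2\le|\Sigma|\lesssim R^{C\eps}N^{d_2}.
\end{equation}
We always have $\|\cS f\|_2^2\lesssim|\Sigma|$ and $\|\cS f\|_\infty^2\lesssim\lambda^d|\Sigma|$. Since $q\le d_1$, these bounds imply \eqref{eq:claim} if $\lambda\lesssim R^\eps$. We may therefore assume that $\lambda$ is large and $\lambda\ge R^\eps$.

Cover $X$ by left translates $z_iB_0$ such that the sets $z_i(CB_0)$ have bounded overlap. Fix $i$ and translate $z_i$ to the origin. Let $t_j=jc$ for $|j|\lesssim N$. Apply Lemma \ref{lem:param} with
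\[
\kappa=(j,E),\qquad\int d\kappa=\frac1N\sum_j\int dE,\qquad g_\kappa=(\Gamma W(t_j)f)(E,\cdot).
\]
On $B_0$, the function $(\cS f)^2$ is bounded by a finite sum of terms $C|\bT\bg|^2$ and a negligible error. We treat one such term. The masses $M_i=\|\bg\|^2$ satisfy $\sum_iM_i\lesssim|\Sigma|$. The first bound in \eqref{eq:claim} follows from \eqref{eq:trivial} and \eqref{eq:mass}.

\medskip\noindent\textbf{Estimate of $\nu$.}
Let $\fB$ be a $\theta$-section of rays, with $\theta\ge h^{1/2}$. Expand $W(t_j)f$ in the functions $\varphi_Z$. By Lemma \ref{lem:param}(2) and (3), up to a negligible error,
\[
\nu(\fB)\lesssim\frac1N\sum_j\int_{\operatorname{dist}(\gamma(Z),\fB)\le K\theta}|\langle f,W(t_j)^*\varphi_Z\rangle|^2\,dZ .
\]
The geodesic $c_Z$ is the ray $\gamma(Z)$, with its arclength origin moved by $O(c)$.

Put $\theta'=CK\theta$, and suppose first that $\theta'\le1$. By Lemma \ref{lem:packet}, we may replace $f$ in the $j$-th term by $f\one_{\Omega_j}$. Here $\Omega_j$ is a union of $O(K^C)$ sets $\Omega_{t_j,\theta'}(\fB')$, where each $\fB'$ is a $\theta'$-section. If $\fB$ is one ball, each $\fB'$ can be taken to be one ball. Since $W(t_j)$ is bounded on $L^2$ and $|f|\le1$, we obtain
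\[
\nu(\fB)\lesssim\max_j|\Omega_j|+O(h^\infty).
\]

If $N\theta'^2\le1$, then $1+N\theta'\le2N^{1/2}$, and we apply Lemma \ref{lem:volume}. If $N\theta'^2>1$, we use instead $\nu(\fB)\lesssim|\Sigma|$ and \eqref{eq:mass}. In either case, the hypothesis of Proposition \ref{prop:osc}(1) holds with
\[
D\sim R^{C\eps}N^{d_2+(d_1-1)/2}.
\]
When $d_1=2$, use the second part of Lemma \ref{lem:volume} if $\theta'\le1$, and \eqref{eq:mass} otherwise. The hypothesis of Proposition \ref{prop:osc}(2) then holds with $D\sim R^{C\eps}N$. In both cases we may take $D\ge M_i$.

\medskip\noindent\textbf{Summation.}
Let $d_1\ge4$. Summing over $i$ by H\"older's inequality gives
\[
\int_X(\cS f)^2\lesssim\lambda^{\frac dq-1+C\eps}|X|^{\frac1q}|\Sigma|^{1-\frac1q}\,(|\Sigma|D)^{\frac1{2q}} .
\]
Since $d-q=d_2+\frac{d_1-1}4$, we have $|\Sigma|D\lesssim R^{C\eps}N^{2(d-q)}$. This proves \eqref{eq:claim}.

For $d_1=2$ we get $\int_X(\cS f)^4\lesssim R^{C\eps}\lambda N|\Sigma|$. Now \eqref{eq:claim} follows from the Cauchy--Schwarz inequality.
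\end{proof}

\subsection{Proof of Proposition \ref{prop:osc}(1): Decoupling and two ends}
Put
\[
p_0=\frac{2(d_1+1)}{d_1-1},\qquad q_0=(p_0/2)'=\frac{d_1+1}2 .
\]
We begin with a decoupling inequality which allows $d_2$ degenerate directions.

\begin{lemma}\label{lem:dec}
Let $\mathcal Q$ be a quadratic form on $\R^{d_1-1}\times\R^{d_2}$ with bounded coefficients, uniformly definite on the first factor. Partition a unit cube into cubes $\tau$ of side $1/K$. Suppose that $\widehat F_\tau$ is supported within $O(K^{-2})$ of the graph of $\mathcal Q$ over $3\tau$. Then
\[
\Big\|\sum_\tau F_\tau\Big\|_{L^{p_0}(\R^d)}^2\lesssim K^{\eps+d_2/q_0}\sum_\tau\|F_\tau\|_{L^{p_0}(\R^d)}^2 .
\]
\end{lemma}

\begin{proof}
For $d_2=0$ this is the theorem of Bourgain and Demeter \cite[Theorem 1.1]{BD}. In general, write the variable as $(\eta',\eta'')$ and group the cubes by their $\eta''$-projections. Separating the $K^{d_2}$ groups costs $K^{d_2(1-2/p_0)}=K^{d_2/q_0}$. This follows by interpolation between orthogonality in $L^2$ and the triangle inequality in $L^\infty$.

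Complete the square:
\[
\mathcal Q(\eta',\eta'')=\mathcal Q_1(\eta'+A\eta'')+\mathcal Q_2(\eta'').
\]
On one group, $\mathcal Q_2$ is affine up to $O(K^{-2})$. After an affine change of variables, the supports lie in cylinders over boundedly overlapping caps of a paraboloid in $\R^{d_1}$. Apply \cite{BD} with the remaining $d_2$ spatial variables fixed, and then use Minkowski's inequality.
\end{proof}

Let $B$ be a cube of side $2cr$ with centre $z_B$ near the origin. Use the packets at scale $r$ around $z_B$, with $\theta=(h/r)^{1/2}$, and define
\[
\TT_\gamma=\{z\in B:|\partial_\omega\phi(z,\omega_\gamma)-v_\gamma|\le2Kr\theta\}.
\]
These tubes do not depend on $E$.

\begin{lemma}\label{lem:weighted}
Let $K^{12}h\le r\le1$, $g=\int b(\gamma)e_\gamma\,d\gamma$ and $Y\subset B$. Then
\[
\int_Y|T_Eg|^2\lesssim K^C\lambda^{\frac d{q_0}-1}\int|b(\gamma)|^2|Y\cap\TT_\gamma|^{\frac1{q_0}}d\gamma+O(h^\infty)|Y|^{\frac1{q_0}}\|b\|_2^2 .
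\]
\end{lemma}

\begin{proof}
We omit negligible errors. For a dyadic cube $\tau$ in $\omega$-space, let $g_\tau=\int_{\omega_\gamma\in\tau}b(\gamma)e_\gamma\,d\gamma$. If $\tau$ has side at least $\theta$, then $g_\tau$ is supported in $3\tau$.

\medskip\noindent\textbf{One step.}
Let $\tau$ have centre $\omega_\tau$ and side $\varrho=K^{-j}$, where $K^3\theta\le\varrho\le K^{-3}$. By \eqref{eq:phase}, $x_1$ and $v=\partial_\omega\phi(z,\omega_\tau)$ form a system of coordinates. Tile by boxes $\Box$ of length $K^3h\varrho^{-2}$ in $x_1$ and of width $K^3h\varrho^{-1}$ in $v$. On $2\Box$ write
\[
x_1=x_1^0+h\varrho^{-2}\tilde s,\qquad v=v^0+h\varrho^{-1}\tilde v,\qquad\omega=\omega_\tau+\varrho\eta .
\]
Taylor's formula gives
\[
\lambda\big(\phi(z,\omega)-\phi(z,\omega_\tau)\big)=\Psi(\eta)+\tilde v\cdot\eta+\tilde s\,\mathcal Q(\eta)+\mathcal E .
\]
Here $\mathcal Q$ is the quadratic form of $\frac12\partial_{x_1}\partial_\omega^2\phi$ at the centre of $\Box$, the $x_1$-derivative being taken at fixed $v$. By \eqref{eq:phase}, it satisfies the hypothesis of Lemma \ref{lem:dec}. The error $\mathcal E$ and all its derivatives in $K^{-3}(\tilde s,\tilde v)$ are
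\[
O(K^3\varrho+K^6h\varrho^{-2})=O(1).
\]

Let $\tau'\subset\tau$ have side $\varrho/K$. Multiply $e^{-i\lambda E\phi(z,\omega_\tau)}T_Eg_{\tau'}$ by a cutoff which equals $1$ on $\Box$ and is supported in $2\Box$. After dilation by $E$, its Fourier transform in $(\tilde v,\tilde s)$ decays rapidly at scale $K^{-3}$ away from the corresponding cap of the graph of $\mathcal Q$. It is thus negligible outside the $K^{-2}$-neighbourhood of that cap. Lemma \ref{lem:dec} yields
\[
\|T_Eg_\tau\|_{L^{p_0}(\Box)}^2\lesssim K^{\eps+d_2/q_0}\sum_{\tau'\subset\tau}\|T_Eg_{\tau'}\|_{L^{p_0}(2\Box)}^2 .
\]

Now let $w_\tau\ge0$ be a weight. Choose $w_{\Box,\tau'}\ge0$, supported in $2\Box$ and of unit $L^{q_0}$ norm, such that
\[
\|T_Eg_{\tau'}\|^2_{L^{p_0}(2\Box)}=\int|T_Eg_{\tau'}|^2w_{\Box,\tau'} .
\]
Put $w_{\tau'}=\sum_\Box\|w_\tau\|_{L^{q_0}(\Box)}w_{\Box,\tau'}$. H\"older's inequality on each box gives
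\begin{equation}\label{eq:step}
\int|T_Eg_\tau|^2w_\tau\lesssim K^{\eps+d_2/q_0}\sum_{\tau'\subset\tau}\int|T_Eg_{\tau'}|^2w_{\tau'} .
\end{equation}
By bounded overlap, $\|w_{\tau'}\|_{L^{q_0}(S)}\lesssim\|w_\tau\|_{L^{q_0}(S^+)}$ for every set $S$. Here $S^+$ is the union of the boxes whose doubles meet $S$.

The boxes have diameter $O(K^{-3}r)$. If $\omega_\gamma\in\tau$, then $\partial_\omega\phi(z,\omega_\gamma)$ varies by $O(K^3h/\varrho)=O(r\theta)$ on $2\Box$. So passing from $S$ to $S^+$ widens a tube around $\gamma$ by only $O(r\theta)$.

\medskip\noindent\textbf{Iteration.}
Split $g$ into cubes of side $K^{-3}$, at a cost $K^C$, and start with $w_\tau=\one_Y$. Apply \eqref{eq:step} until the side is less than $K^3\theta$. There are $O(1/\eps)$ steps, and all weights are supported in $2B$. We obtain
\[
\int_Y|T_Eg|^2\lesssim K^C\theta^{-d_2/q_0}\sum_\tau\int|T_Eg_\tau|^2w_\tau .
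\]
Let $\TT_\gamma'=\{z\in2B:|\partial_\omega\phi(z,\omega_\gamma)-v_\gamma|\le Kr\theta\}$. For $\omega_\gamma\in\tau$, the final weights satisfy
\[
\|w_\tau\|_{L^{q_0}(\TT'_\gamma)}\lesssim|Y\cap\TT_\gamma|^{1/q_0}.
\]

For fixed $z$, the rays with $\omega_\gamma\in\tau$ and $z\in\TT_\gamma'$ have $d\gamma$-measure $O(K^C)$. By \eqref{eq:tube} and the Cauchy--Schwarz inequality,
\[
|T_Eg_\tau|^2\lesssim K^C(r\theta)^{1-d}\int_{\omega_\gamma\in\tau}|b(\gamma)|^2\one_{\TT_\gamma'}\,d\gamma\qquad\text{on }2B .
\]
Integrate against $w_\tau$, using H\"older's inequality and $|\TT'_\gamma|\lesssim K^Cr^d\theta^{d-1}$. Apart from $K^C$, the resulting factor is
\[
\theta^{-d_2/q_0}\,r\,(r^d\theta^{d-1})^{-1/q_0}=h^{1-d/q_0}\theta^{-2+(d_1+1)/q_0}=h^{1-d/q_0}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:osc}(1)]
Start with the cube $[-c,c]^d$. Repeatedly divide each cube into $K^d$ children, stopping at the first scale $r=K^{-j}$ with $r<K^{12}h$. There are $O(1/\eps)$ generations. We attach a function $\bg_B$ to each cube $B$, beginning with $\bg$. Using the packets of $B$, put
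\[
M_B=\|\bg_B\|^2,\qquad d\nu_B=|\langle\bg_B,e_\gamma\rangle|^2d\gamma .
\]

For each ray $\gamma$, choose measurably a child $B(\gamma)$ of $B$ which maximizes $|X\cap\TT_\gamma\cap B'|$ among the children $B'$. Write $\gamma\sim B'$ if $B'$ equals or touches $B(\gamma)$. Define
\[
\bg_{B'}=\int_{\gamma\sim B'}\langle\bg_B,e_\gamma\rangle e_\gamma\,d\gamma,\qquad
I_{B'}=\int_{X\cap B'}|\bT(\bg_B-\bg_{B'})|^2 .
\]
The supports in $\omega$ grow by only $o(1)$ during this process. We have $\sum_{B'}M_{B'}\le3^dM_B$ and
\begin{equation}\label{eq:rec}
\int_{X\cap B}|\bT\bg_B|^2\le2\sum_{B'}\int_{X\cap B'}|\bT\bg_{B'}|^2+2\sum_{B'}I_{B'} .
\end{equation}

\medskip\noindent\textbf{The density bound is inherited.}
Let $e'_{\gamma'}$ be the packets of $B'$, with aperture $\theta'=K^{1/2}\theta$. The inner product $\langle e_\gamma,e'_{\gamma'}\rangle$ vanishes unless $|\omega_\gamma-\omega_{\gamma'}|\le2\theta'$. On the common support, the gradient of the phase difference is $\lambda E(v_{\gamma'}-v_\gamma+O(\theta'))$. Since $\lambda\theta\theta'\ge1$, the inner product is negligible for $|\gamma-\gamma'|\ge K\theta'$.

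Write $\mathcal A^\delta$ for the $\delta$-neighbourhood of a set $\mathcal A$ of rays. Split the integral defining $\bg_{B'}$ according to whether $\gamma\in\mathcal A^{K\theta'}$. This gives
\[
\nu_{B'}(\mathcal A)\le2\nu_B(\mathcal A^{K\theta'})+O(h^\infty)M .
\]
The apertures increase geometrically. So for every cube $B$, with aperture $\theta$,
\begin{equation}\label{eq:inherit}
\nu_B(\mathcal A)\lesssim\nu(\mathcal A^{2K\theta})+O(h^\infty)M .
\end{equation}

\medskip\noindent\textbf{Rays through two points.}
Let $B$ not be in the last generation. Let $z,\tilde z\in B$ satisfy $|z-\tilde z|\ge cr/K$, and put $\mathcal A=\{\gamma:z,\tilde z\in\TT_\gamma\}$. If $\mathcal A$ is nonempty, then \eqref{eq:phase} and $\theta\le K^{-6}$ imply $|x_1-\tilde x_1|\sim|z-\tilde z|$.

The function $\Phi(\omega)=\partial_\xi\phi(z,\omega)-\partial_\xi\phi(\tilde z,\omega)$ satisfies
\[
\partial_\xi\Phi=-(x_1-\tilde x_1)(I+O(c_0)),\qquad|\partial_\mu\Phi|\lesssim|x_1-\tilde x_1| .
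\]
For $\gamma\in\mathcal A$ we have $|\Phi(\omega_\gamma)|\le4Kr\theta$. Hence, once $\mu$ is known up to $O(\theta)$, both $\xi$ and $v_\gamma$ are determined up to $O(K^2\theta)$. So $\mathcal A^{2K\theta}$ is covered by $O(K^C)$ $\theta$-sections. By \eqref{eq:inherit},
\begin{equation}\label{eq:two}
\nu_B\{\gamma:z,\tilde z\in\TT_\gamma\}\lesssim K^CD\theta^{d_1-1}.
\end{equation}

\medskip\noindent\textbf{Estimate of $I_{B'}$.}
If $\gamma\not\sim B'$, then
\[
|X\cap B'\cap\TT_\gamma|^2\le|X\cap B'\cap\TT_\gamma|\,|X\cap B(\gamma)\cap\TT_\gamma|,
\]
and the two cubes are at distance at least $cr/K$. By Fubini's theorem and \eqref{eq:two},
\[
\int_{\gamma\not\sim B'}|X\cap B'\cap\TT_\gamma|^2\,d\nu_B\lesssim K^CD\theta^{d_1-1}|X\cap B|^2 .
\]
Apply Lemma \ref{lem:weighted} for each $\kappa$, integrate in $\kappa$, and use H\"older's inequality. Since $M_B\lesssim D$, the error term is absorbed, and
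\[
I_{B'}\lesssim K^C\lambda^{\frac d{q_0}-1}|X\cap B|^{\frac1{q_0}}M_B^{1-\frac1{2q_0}}\big(D\theta^{d_1-1}\big)^{\frac1{2q_0}} .
\]
On the other hand, \eqref{eq:trivial} gives $I_{B'}\lesssim rM_B=h\theta^{-2}M_B$.

Take the geometric mean of these two bounds, with weights $q_0/q$ and $1-q_0/q$. The exponent of $\theta$ is
\[
\frac{d_1-1}{2q}-2\Big(1-\frac{q_0}q\Big)=\frac{3d_1+1-4q}{2q}=0 .
\]
Therefore
\begin{equation}\label{eq:IB}
\sum_{B'}I_{B'}\lesssim K^C\lambda^{\frac dq-1}|X\cap B|^{\frac1q}M_B^{1-\frac1{2q}}D^{\frac1{2q}} .
\end{equation}

For $B$ in the last generation, \eqref{eq:trivial} gives
\[
\int_{X\cap B}|\bT\bg_B|^2\lesssim\min\{\lambda^{d-1}|X\cap B|,\,K^{12}h\}\,M_B ,
\]
which is also bounded by the right side of \eqref{eq:IB}. In each generation $\sum_BM_B\lesssim M$. So H\"older's inequality gives
\[
\sum_B|X\cap B|^{\frac1q}M_B^{1-\frac1{2q}}\lesssim|X|^{\frac1q}M^{1-\frac1{2q}} .
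\]
Iterating \eqref{eq:rec} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:osc}(2): The first Heisenberg group}
Now $\omega=(\xi,\mu)\in\R^2$, and we use only top scale packets. The amplitude is independent of $u$, so we may integrate over all $u\in\R$.

For a dyadic cube $\fb$ of rays, of side $\theta\ge Kh^{1/2}$ and centre $(\omega_\fb,v_\fb)$, put
\[
\bg_\fb=\int_\fb\langle\bg,e_\gamma\rangle e_\gamma\,d\gamma,\qquad\bw_\fb=\bT\bg_\fb .
\]
Then $\|\bg_\fb\|^2\le\nu(\fb)$. By \eqref{eq:tube}, $\bw_\fb$ is negligible outside the tube
\begin{equation}\label{eq:btube}
|\partial_\omega\phi(z,\omega_\fb)-v_\fb|\le C\theta .
\end{equation}
Cubes of the same side over the same $\omega$-square give boundedly overlapping tubes.

We claim that, if $K^2h^{1/2}\le\theta\le1/K$, then
\begin{equation}\label{eq:L4step}
\|\bw_\fb\|_4^4\lesssim K^2\sum_{\fb'\subset\fb}\|\bw_{\fb'}\|_4^4+K^C\lambda\,\nu(\fb)^2,
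\end{equation}
where the cubes $\fb'$ have side $\theta/K$.

This implies the proposition. Indeed, split $\bg$ into cubes of side $1/K$, at a cost $K^C$, and iterate \eqref{eq:L4step}. At the last scale $\theta<K^2h^{1/2}$, and
\[
\|\bw_\fb\|_4^4\le\|\bw_\fb\|_\infty^2\|\bw_\fb\|_2^2\lesssim(\lambda\theta)^2\nu(\fb)^2\le K^4\lambda\,\nu(\fb)^2 .
\]
Each of the $O(1/\eps)$ scales $\theta$ therefore contributes at most a constant times
\[
K^C\theta^{-2}\lambda\sum_\fb\nu(\fb)^2\lesssim K^C\lambda MD .
\]

It remains to prove \eqref{eq:L4step}. Divide the $\omega$-projection of $\fb$ into squares $\tau$ of side $\theta/K$. Let $\bg_\tau$ and $\bw_\tau$ be the sums of the $\bg_{\fb'}$ and the $\bw_{\fb'}$ lying over $\tau$. By bounded overlap, and up to a negligible error,
\[
\sum_\tau\|\bw_\tau\|_4^4\lesssim\sum_{\fb'}\|\bw_{\fb'}\|_4^4 .
\]
Define the angle $\vartheta(x,\omega)$ by $\nabla_x\phi_0+\frac12J_\mu x=(\cos\vartheta,\sin\vartheta)$. Then
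\begin{equation}\label{eq:angle}
\partial_\xi\vartheta\sim1,\qquad\nabla_x\partial_\xi\phi_0=(\partial_\xi\vartheta)(-\sin\vartheta,\cos\vartheta).
\end{equation}
Fix a large constant $C_1$. We call $\tau,\tau'$ \emph{transverse at $x$} if
\[
|\vartheta(x,\omega_\tau)-\vartheta(x,\omega_{\tau'})|\ge C_1\theta/K .
\]
Fix $x$, put $A_\tau(x)=\|\bw_\tau(x,\cdot)\|_{L^2(du)}$, and let $\tau^*$ maximize $A_\tau(x)$.

\medskip\noindent\textbf{The narrow part.}
By \eqref{eq:angle}, each of the $K$ rows with fixed $\mu$-projection contains $O(1)$ squares which are not transverse to $\tau^*$. For each $\kappa$, the rows have boundedly overlapping Fourier supports in $u$. The smooth projections to these supports have kernels dominated by one integrable function. They are therefore bounded on $L^\infty(du;L^2(d\kappa))$.

Interpolate between orthogonality in $L^2$ and the triangle inequality in $L^\infty$. For the sum over these squares we get
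\[
\Big\|\sum\bw_\tau(x,\cdot)\Big\|_{L^4(du)}^4\lesssim K^2\sum_\tau\|\bw_\tau(x,\cdot)\|_{L^4(du)}^4 .
\]
After integration in $x$, this gives the first term of \eqref{eq:L4step}.

\medskip\noindent\textbf{The broad part.}
For the other squares, Bernstein's inequality in $u$ gives
\[
\|\bw_\tau(x,\cdot)\|_{L^4(du)}^4\lesssim\lambda\theta A_\tau(x)^4\le\lambda\theta A_\tau(x)^2A_{\tau^*}(x)^2 .
\]
Let $S$ be the set of $x$ in the projection of \eqref{eq:btube} at which two given squares $\tau_1,\tau_2$ are transverse. It suffices to show that
\begin{equation}\label{eq:bil}
\int_SA_{\tau_1}^2A_{\tau_2}^2\,dx\lesssim K^C\theta^{-1}\|\bg_{\tau_1}\|^2\|\bg_{\tau_2}\|^2 .
\end{equation}

By Plancherel's theorem in $u$,
\[
A_\tau(x)^2\sim\lambda\iint\Big|\int e^{i\lambda E_\kappa\phi_0(x,\xi,\mu)}a\,g_{\tau,\kappa}(\xi,\mu)\,d\xi\Big|^2d\mu\,d\kappa .
\]
So we fix $E_1,E_2,\mu_1,\mu_2$. For functions $g_i$ supported where $(\xi,\mu_i)\in3\tau_i$, we must prove
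\begin{equation}\label{eq:bil2}
\int_S\prod_{i=1}^2\Big|\int e^{i\lambda E_i\phi_0(x,\xi,\mu_i)}a\,g_i(\xi)\,d\xi\Big|^2dx\lesssim K^C\lambda^{-2}\theta^{-1}\|g_1\|_2^2\|g_2\|_2^2 .
\end{equation}

Let $v^1$ be the first component of $v_\fb$. Introduce coordinates $(x_1,\tilde v)$ and $\eta_i$ by
\[
\partial_\xi\phi_0(x,\omega_\fb)=v^1+\theta\tilde v,\qquad\xi_i=\xi_\fb+\theta\eta_i .
\]
They are bounded on the region of integration, and $dx\sim\theta\,dx_1\,d\tilde v$. By Taylor's formula, $\phi_0(x,\xi_i,\mu_i)$ is the sum of a function of $x$, a function of $\eta_i$, and $\theta^2\Psi_i(x_1,\tilde v,\eta_i)$. The functions $\Psi_i$ are bounded in $C^\infty$.

By \eqref{eq:angle}, the mixed Hessian of $E_1\Psi_1+E_2\Psi_2$ in $(x_1,\tilde v)$ and $(\eta_1,\eta_2)$ has determinant of size
\[
\theta^{-1}|\vartheta(x,\xi_1,\mu_1)-\vartheta(x,\xi_2,\mu_2)|\gtrsim K^{-1}\qquad\text{on }S .
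\]
Split both sets of variables into squares of side a small multiple of $1/K$. On each pair of squares, H\"ormander's $TT^*$ argument \cite{Ho} applies with parameter $\lambda\theta^2$. Integration by parts bounds its kernel by $K^C(1+\lambda\theta^2|\eta-\eta'|)^{-3}$. So the squared operator norm is $O(K^C(\lambda\theta^2)^{-2})$.

Undoing the changes of variables contributes $\theta^3$. This proves \eqref{eq:bil2}, and hence \eqref{eq:bil} and \eqref{eq:L4step}. \qed

\subsection{Proof of Theorem \ref{thm:main}: Stein's square function on M\'etivier groups}
We have
\[
\fS^\alpha(\cL)f=\Big(\int_0^\infty|m(\sqrt\cL/t)f|^2\frac{dt}t\Big)^{1/2},\qquad m(\tau)=2\alpha\tau^2(1-\tau^2)_+^{\alpha-1}.
\]
Decompose
\[
m(\tau)=m_0(\tau^2)+\sum_{R\ge8\text{ dyadic}}R^{1-\alpha}m_R(R(1-\tau)).
\]
Here $m_0$ is smooth and compactly supported, $m_0(0)=0$, and the $m_R$ are bounded in $C^\infty$ and supported in $[\frac14,4]$. The square function of $m_0$ is bounded on $L^p$ by Littlewood--Paley theory \cite{FS}.

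Fix $R$. For $k\in\mathbb Z$, define an operator with values in $L^2([1,2])$ by
\[
G_kf(t)=m_R\big(R(1-2^{-k}\sqrt\cL/t)\big)f .
\]
Put $A=R^{d\sigma-1+\eps}$, so that $A\ge R^{-1/2}$. Since $\alpha>d\sigma$, it suffices to prove
\begin{equation}\label{eq:global}
\Big\|\Big(\sum_k|G_kf|^2\Big)^{1/2}\Big\|_p\lesssim A\log R\,\|f\|_p .
\end{equation}

\medskip\noindent\textbf{One scale.}
Take $\chi=1$ on $[\frac14,4]$. By Fourier inversion,
\[
G_0f(t)=\frac t{2\pi R}\int\widehat{m_R}(ts/R)\,e^{ist}e^{-is\sqrt\cL}\chi(\cL)f\,ds .
\]
Regard the variable $t$ in $t\,\widehat{m_R}(ts/R)$ as an independent parameter, and apply the Sobolev embedding on $[1,2]$ to that parameter. Plancherel's theorem then gives, for every $n$,
\[
|G_0f|^2\lesssim_nR^{-2}\int(1+|s|/R)^{-n}|e^{-is\sqrt\cL}\chi(\cL)f|^2ds .
\]
Proposition \ref{prop:local}, applied with $2^jR$ for $j\ge0$, yields $\|G_0\|_{p\to p}\lesssim A$. By scaling,
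\begin{equation}\label{eq:supk}
\big\|\sup_k|G_kf|\big\|_p^p\lesssim A^p\sum_k\|\chi(4^{-k}\cL)f\|_p^p\lesssim A^p\|f\|_p^p .
\end{equation}
The last inequality follows by interpolation between $p=2$ and $p=\infty$.

\medskip\noindent\textbf{All scales.}
We use the sharp function, following Seeger \cite{Se88}. It is enough to treat finitely many $k$, with uniform constants. By the spectral theorem, $(G_k)_k$ has $L^2$ norm $O(R^{-1/2})$. By \cite{Hu}, the kernel of $G_0$ and its horizontal derivatives are bounded by $CR^{C_2}(1+\|z\|)^{-Q-1}$, where $\|z\|$ is the sub-Riemannian distance to the origin.

Let $B$ be a sub-Riemannian ball of radius $\rho$. The maximal functions below are evaluated at any point of $B$.
\begin{itemize}
\item If $2^k\rho\le R^{-C_2-1}$, the oscillation of $G_kf$ on $B$ is $O(R^{C_2}2^k\rho\,\mathcal Mf)$.
\item If $2^k\rho\ge R^{C_2+1}$, then $|G_k(f\one_{G\setminus2B})|\lesssim R^{C_2}(2^k\rho)^{-1}\mathcal Mf$ on $B$. The contribution of $f\one_{2B}$ to all these $k$ together is controlled by the $L^2$ bound.
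\item There are $O(\log R)$ remaining values of $k$.
\end{itemize}
So the sharp function of the vector $(G_kf)_k$ is bounded by a constant times
\[
R^{-1/2}\mathcal M(|f|^2)^{1/2}+(\log R)\,\mathcal M\big(\sup_k|G_kf|\big).
\]
Since $p>2$, the Fefferman--Stein inequality and \eqref{eq:supk} give \eqref{eq:global}. \qed

\section{Necessary conditions and applications}\label{sec:app}

We recall two consequences of the Riemann--Liouville formula. They are due to \cite{CGT,Ca85} on $\R^n$; see \cite[Sections 4.1 and 4.2]{Si} for $G$. For $s>\frac12$ and $1<p<\infty$,
\begin{equation}\label{eq:CGT}
\|F(\cL)f\|_p\lesssim\|F\|_{L^2_{s,sloc}}\|\fS^s(\cL)f\|_p .
\end{equation}
If moreover $\supp F\subset[\frac12,2]$, then
\begin{equation}\label{eq:Carb}
\sup_{t>0}|F(t\cL)f|\lesssim\|F\|_{L^2_s}\,\fS^s(\cL)f .
\end{equation}

\subsection{Proof of Theorem \ref{thm:nec}: Necessary conditions on M\'etivier groups}
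Geodesics from the origin with bounded $\mu$ stay within $O(r^3)$ of the plane $u=0$ up to length $r$. A wave of frequency $1/h$ focusing at the origin therefore remains in a slab of thickness $h$ up to distance $h^{1/3}$. We use this to prove the following.

\begin{proposition}\label{prop:lower}
Let $2\le p<\infty$. There is $F_0\in C_c^\infty(\R)$ such that, for small $h$ and $h\le r\le h^{1/3}$, the multiplier $F_h(E)=F_0((E-1)/h)$ satisfies
\[
\|F_h(\cL)\|_{p\to p}\gtrsim r^{1/2}(r^{d_1}h^{d_2})^{-\sigma}.
\]
\end{proposition}

Taking $r=h$ and $r=h^{1/3}$, we obtain $\|F_h(\cL)\|_{p\to p}\gtrsim h^{1/2-\alpha_G(p)}$. Since $\|F_h\|_{L^2_\alpha}\lesssim h^{1/2-\alpha}$, part (1) of Theorem \ref{thm:nec} follows from \eqref{eq:Carb}.

For part (2), the operators $S_R^\alpha(\cL)$ are uniformly bounded, by dilation. The Riemann--Liouville formula reads
\[
F_h(\cL)=c_\alpha\int_0^\infty F_h^{(\alpha+1)}(s)\,s^\alpha S_{\sqrt s}^\alpha(\cL)\,ds .
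\]
Here the Weyl derivative $F_h^{(\alpha+1)}$ is supported in $s\le2$ and has $L^1$ norm $O(h^{-\alpha})$. Thus $\|F_h(\cL)\|_{p\to p}\lesssim h^{-\alpha}$, and (2) follows.

\begin{proof}[Proof of Proposition \ref{prop:lower}]
By dilation we may replace $\cL$ by $H$. Let $\beta\ge0$ be smooth and supported in $(1,2)$, with $\beta(\frac32)>0$. Let $\psi$ be smooth and supported in a small ball around $0$, with $\psi(0)=1$. Put $\Delta=(H-1)/h$ and
\[
k_r=\int\beta(t/r)e^{it/h}U(t)\psi(hD_u)\delta_0\,dt=r\widehat\beta(r\Delta)\psi(hD_u)\delta_0 .
\]
Mehler's formula (see \cite[Proposition 4]{MM}) gives
\[
k_r(x,u)=c\,h^{-d_2-d_1/2}\iint e^{i\Phi/h}\beta(t/r)\,t^{-d_1/2}a_0(t\mu)\psi(\mu)\,dt\,d\mu .
\]
Here $c\ne0$, the function $a_0$ is smooth with $a_0(0)=1$, and
\[
\Phi=t+\mu\cdot u+\frac1{4t}\big\langle t|J_\mu|\cot(t|J_\mu|)x,x\big\rangle
=t+\mu\cdot u+\frac{|x|^2}{4t}-\frac t{12}|J_\mu x|^2+O(t^3|\mu|^4|x|^2).
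\]
The expansion can be differentiated.

\medskip\noindent\textbf{Estimate of $k_1$.}
For $|x|\le1$ or $|x|\ge5$, the phase is nonstationary in $t$. For $|u|\gg1+|x|^2$, it is nonstationary in $\mu$. For $1\le|x|\le5$, it is uniformly convex in $t$. It is also uniformly concave in $\mu$ there, because $|J_\mu x|\gtrsim|\mu||x|$. So there is at most one critical point, and it is nondegenerate.

Stationary phase in these $d_2+1$ variables gives
\[
|k_1(z)|\lesssim_nh^{-(d-1)/2}(1+|z|)^{-n}.
\]
It also gives $|k_1|\gtrsim h^{-(d-1)/2}$ on a fixed neighbourhood of $\{|x|=3,\ u=0\}$, where the critical point is near $(t,\mu)=(\frac32,0)$. The upper bound applies to $\Delta k_1$ as well, since this amounts to replacing $\beta$ by $-i\beta'$. Hence
\begin{equation}\label{eq:k1}
\|k_1\|_p+\|\Delta k_1\|_2\lesssim h^{-(d-1)/2}\lesssim\|k_1\|_2 .
\end{equation}

\medskip\noindent\textbf{Estimate of $k_r$.}
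Substitute $t=rt'$, $x=rx'$ and $u=hu'$. Then
\[
\frac\Phi h=\frac rh\Big(t'+\frac{|x'|^2}{4t'}\Big)+\mu\cdot u'+\frac{r^3}hB(t',\mu,x'),
\]
where $B$ is a quadratic form in $x'$ with uniformly smooth coefficients. Since $r^3\le h$, each $\mu$-derivative of the last term is $O(|x'|^2)$.

First integrate by parts in $\mu$, to gain decay in $u'$. Then use van der Corput's lemma in $t'$ for $1\le|x'|\le5$, and integration by parts in $t'$ otherwise. We obtain
\[
|k_r(x,u)|\lesssim_nh^{-d_2}(hr)^{-d_1/2}\,r\,(h/r)^{1/2}\big(1+|x|/r+|u|/h\big)^{-n}.
\]
As $1/p'=\frac12+\sigma$, it follows that
\begin{equation}\label{eq:kr}
\|k_r\|_{p'}\lesssim h^{-(d-1)/2}r^{1/2}(r^{d_1}h^{d_2})^{\sigma}.
\end{equation}

\medskip\noindent\textbf{The pairing.}
Let $\chi_0\in C_c^\infty(\R)$ take values in $[0,1]$ and equal $1$ on $[-1,1]$. For a large constant $A$, put
\[
F_0(\tau)=\chi_0(\tau/A)\overline{\widehat\beta(\tau)} .
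\]
Since $\widehat\beta(\Delta)k_r=r\widehat\beta(r\Delta)k_1$, the spectral theorem gives
\begin{align*}
\langle F_h(H)k_1,k_r\rangle&=r\big\langle\chi_0(\Delta/A)k_1,\widehat\beta(r\Delta)k_1\big\rangle\\
&=r\Big(\widehat\beta(0)\|k_1\|_2^2+O\big(A^{-2}\|\Delta k_1\|_2^2+rA\|k_1\|_2^2\big)\Big).
\end{align*}
Fix $A$ large, and then take $h$ small. By \eqref{eq:k1}, the pairing has modulus at least a constant times $rh^{1-d}$. It is also at most $\|F_h(H)\|_{p\to p}\|k_1\|_p\|k_r\|_{p'}$. Now \eqref{eq:k1} and \eqref{eq:kr} give the result.
\end{proof}

\subsection{Proof of Corollaries \ref{cor:app} and \ref{cor:conj}: Multipliers and maximal means}
Part (1) of Corollary \ref{cor:app} follows from Theorem \ref{thm:main}, \eqref{eq:CGT} and duality.

For part (2), write $(1-E)_+^\alpha=F_1(E)+F_2(E)$ on $[0,\infty)$, where $F_1$ is smooth and compactly supported and $F_2$ is supported in $[\frac12,1]$. The maximal operator of $F_1$ is dominated by $\mathcal M$. The function $F_2$ belongs to $L^2_s$ for $s<\alpha+\frac12$. Choose such an $s$ with $s>d\sigma$, and apply \eqref{eq:Carb} and Theorem \ref{thm:main}. Almost everywhere convergence follows by the density of Schwartz functions.

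For $\frac{2\mathcal N}{\mathcal N-1}<p<\frac{2d_1}{d_1-1}$, we have $\alpha_G(p)-\frac12>\max\{d\sigma-\frac12,0\}$. Any $\alpha$ strictly between these two numbers gives the first assertion of Corollary \ref{cor:conj}, by Theorem \ref{thm:nec}. On $\mathbb H^1$ this interval of exponents is $\frac52<p<4$. The range $p\ge4$ is covered by Theorem \ref{thm:main} and Corollary \ref{cor:app}. \qed

\end{document}
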